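\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{conjx}[thmx]{Conjecture}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\lSFT}{lSFT}
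\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\title{Links of terminal quotient singularities are not exactly fillable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the contact link of a nontrivial isolated terminal quotient singularity $\C^n/G$ has no exact filling, as conjectured by Zhou. We also show that every exact orbifold filling of the link is diffeomorphic to $\D^{2n}/G$ when $G\cap SU(n)$ is cyclic, when $G$ is a solvable subgroup of $SU(2)$ acting diagonally, and when $G$ is any solvable group and $n>|G|^2$. The proofs combine equivariant Floer theory at large primes with a construction of the group transfer from holomorphic planes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A contact manifold may bound a symplectic manifold without bounding an exact one. Links of isolated singularities are a natural place to study this difference, because a resolution gives a strong filling of the link and a smoothing gives an exact one. Isolated quotient singularities of complex dimension at least three are rigid by a theorem of Schlessinger \cite{Sch}, so one may ask whether their links have exact fillings at all. Eliashberg conjectured a negative answer for the simplest of them, $(\RP^{2n-1},\xi_{\std})$ with $n\ge3$. This was proved by Zhou \cite{Z1} for $n\neq 2^k$, and by Ghiggini and Niederkr\"uger \cite{GN} for odd $n$ by another method. The powers of two are treated in \cite{Z2}, which also proposes two conjectures about general quotient singularities. These conjectures are our subject.

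Let $G\subset U(n)$ be a finite group acting freely on the unit sphere, and let $Y=(S^{2n-1}/G,\xi_{\std})$. If $g\ne1$ has eigenvalues $e^{2\pi i\theta_j}$ with $0<\theta_j<1$, put $\age(g)=\sum_j\theta_j$. By the Reid--Tai criterion, $\C^n/G$ is \emph{terminal} exactly when $\age(g)>1$ for all $g\neq1$. A nontrivial terminal quotient has $n\geq3$, since $\age(g)+\age(g^{-1})=n$.

\subsection{Non-existence of exact fillings}

\begin{conjx}[{\cite[\S1.3]{Z2}}]\label{conj:no}
If $G\neq1$ and $\C^n/G$ is terminal, then $Y$ has no exact filling.
\end{conjx}

Zhou verified this for $n=3$, for odd $n$ when $G$ has an even number of conjugacy classes, for many cyclic groups, and for most diagonal actions of subgroups of $SU(2)$. To our knowledge no further cases were known. The arguments of \cite{Z2} depend on the arithmetic of Betti numbers and Chern classes, and they leave open examples as simple as the scalar action of $\Z/3$ on $\C^9$ and the action of the quaternion group $Q_8$ on $\C^4$. We prove the conjecture in full.

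\begin{thmx}\label{thm:no}
The contact link of a nontrivial isolated terminal quotient singularity has no exact filling.
\end{thmx}

\begin{remark}
It follows that there is no symplectically aspherical strong filling either. Such a filling has finite fundamental group by \cite[Proposition 5.1]{Z2}, so its symplectic form is exact. Since $H^1(Y;\R)=0$, the primitive can be chosen to extend the Liouville form near the boundary.
\end{remark}

\subsection{Uniqueness of exact orbifold fillings}

The link always has the exact orbifold filling $\D^{2n}/G$. The second conjecture strengthens the first, and is modelled on the Eliashberg--Floer--McDuff theorem \cite{McD}.

\begin{conjx}[{\cite[\S1.4]{Z2}}]\label{conj:unique}
If $\C^n/G$ is terminal, then every exact orbifold filling of $Y$ is diffeomorphic to $\D^{2n}/G$ as an orbifold.
\end{conjx}

This was known for the trivial group \cite{GZ}, and for $G=\Z/2$ with $n$ odd \cite{Z2}. The recent rigidity theorems of \cite{Z3} concern a different class of contact manifolds, the boundaries of complements of projective hypersurfaces.

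\begin{thmx}\label{thm:unique}
Let $\C^n/G$ be a nontrivial isolated terminal quotient singularity with $G$ solvable, and put $G_1=G\cap SU(n)$. Suppose that $G_1$ preserves a complex subspace $0\neq V\neq\C^n$ such that one of the following holds:
\begin{enumerate}
\item[(i)] $\age(g)>\dim V$ for all $g\in G_1\setminus\{1\}$;
\item[(ii)] $\dim V=2$, and $G_1$ acts on $V$ with determinant one.
\end{enumerate}
Then every exact orbifold filling of $Y$ is diffeomorphic to $\D^{2n}/G$.
\end{thmx}

\begin{corx}\label{cor}
Conjecture \ref{conj:unique} holds in each of the following cases.
\begin{enumerate}
\item $G\cap SU(n)$ is cyclic. This includes all terminal lens spaces, in particular $\RP^{2n-1}$ for every $n\geq3$, and all $G$ when $n$ is an odd prime.
\item $G\subset SU(2)$ has type $A$, $D$, $E_6$ or $E_7$ and acts diagonally on $(\C^2)^k$, $k\geq2$.
\item $G$ is solvable and $n>|G|^2$.
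\end{enumerate}
\end{corx}

We do not prove Conjecture \ref{conj:unique} in full. It remains open for non-solvable groups, and for those representations of solvable groups, finitely many for each group, that satisfy neither (i) nor (ii). See Remark \ref{rmk:left}.

\subsection{Method}

From \cite{Z2} we take the filtration of positive symplectic cohomology by Conley--Zehnder indices computed on the boundary, together with the computation of its leading term. There are then three steps. The first is the following statement.

\begin{thmx}\label{thm:H2}
If $W$ is an exact orbifold filling of the link of a nontrivial isolated terminal quotient singularity, then $H^2(W;\Q)=0$.
\end{thmx}

To prove it, we count $\Z/p$-equivariant Floer cylinders meeting a codimension two cycle at $p$ points. This is a Floer version of an operation of Seidel and Wilkins \cite{SW}. Neck-stretching shows that the count vanishes on non-constant orbits when $p$ is large.

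The second step applies to manifold fillings. It uses the equivariant pair-of-pants product of Seidel \cite{Se} and Shelukhin--Zhao \cite{SZ} to show that $g^p$ is conjugate to $g$ for every $g\in G$ and every large prime $p$. Only $\Z/2$ and $Q_8$ pass this test.

The third step uses the holomorphic planes asymptotic to a fixed complex line, in the spirit of \cite{McD,GN}. The stabilizer $K\subset G$ of the line acts on their moduli space. Thanks to Theorem \ref{thm:H2}, the degenerate planes and the planes with symmetry sweep out a set of codimension at least four. It follows that the transfer $G\to K$ vanishes on loops that bound in the filling. This gives Theorem \ref{thm:unique}, which in turn excludes $\Z/2$ and $Q_8$.

\subsection*{Organization of the paper}
Conventions are fixed in \S\ref{s2}. The three steps occupy \S\ref{s3}, \S\ref{s4} and \S\ref{s5}, and the main results are deduced in \S\ref{s6}. Appendix \ref{app} contains two lemmas on finite groups.

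\section{Basics of the link and its orbifold fillings}\label{s2}

\subsection{Reeb dynamics}
Until the end of \S\ref{s4} we assume that $G\neq1$ and that
\[
\mu:=\min_{g\neq1}\age(g)>1 .
\]
We use the round contact form, scaled so that the Reeb flow is $z\mapsto e^{2\pi it}z$. Its closed orbits come in Morse--Bott families. Each has a free homotopy class $(g)\in\Conj(G)$ in $Y$, which we call its \emph{class}, and a rational Conley--Zehnder index $\mu_{\rm CZ}$ computed in $Y$. Let $\lSFT(\gamma)$ be the least SFT degree of an orbit obtained by perturbing the family of $\gamma$. The index formulas in \cite[\S2.2]{Z2} give
\begin{equation}\label{eq:lsft}
\lSFT(\gamma)\geq2\mu-2>0
\end{equation}
for every closed orbit. This is an instance of McLean's relation between indices and discrepancies \cite{McL}.

\subsection{Exact orbifolds}
Fillings are compact and connected. An exact orbifold $W$ with smooth convex boundary has finitely many singular points $q$, each modelled on an isolated singularity $\C^n/G_q$ \cite{GZ}. Let $W^\circ$ be the smooth locus. Then $\pi_1^{\rm orb}(W)=\pi_1(W^\circ)$ and $H^2(W;\Q)=H^2(W^\circ;\Q)$. Every finite cover of $W^\circ$ extends to an exact orbifold covering $W$. After enlarging and rescaling $W$, we identify the end of the completion $\widehat W$ over $Y$ with $\{|z|\geq1\}/G$.

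\begin{lemma}\label{lem:CY}
Suppose that the canonical bundle of $W^\circ$ is trivial. If $S^{2n-1}/G'$ is a standard boundary component or the link of a singular point, then $G'\subset SU(n)$. The trivialization can be chosen to equal $dz_1\wedge\dots\wedge dz_n$ near all such links.
\end{lemma}

\begin{proof}
On $S^{2n-1}/G'$ the anticanonical bundle is the flat bundle of the character $\det$, and $H^2(S^{2n-1}/G';\Z)=\Hom(G',S^1)$. So the character is trivial. Any two trivializations over the link are homotopic, since $H^1(S^{2n-1}/G';\Z)=0$.
\end{proof}

\section{Equivariant symplectic cohomology of fillings}\label{s3}

Let $W$ be an exact orbifold filling of $Y$. Coefficients are in $\F=\F_p$, where $p$ is a prime larger than both $|G|$ and $n+1$.

\subsection{The Floer complexes}
Our Hamiltonians $H$ are obtained as follows. Start with a function that vanishes on $W$, is convex in the symplectization coordinate, and is eventually linear with slope slightly above an integer. Add a small time-dependent perturbation, supported away from $W$, that makes the non-constant orbits non-degenerate. Finally add a much smaller Morse function on $W$, increasing towards the boundary. We require the singular points to be local maxima with a common value, larger than all other critical values.

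As in \cite{Z2}, the action is $\cA(x)=-\int x^*\lambda+\int H\,dt$, and the differential increases it. Non-constant orbits have action bounded above by a negative constant. For such an orbit we define the \emph{degree} $|x|=n-\mu_{\rm CZ}(x)\in\Q$. By \eqref{eq:lsft}, $|x|<2n$. The degree need not be a grading of the Floer complex, because $c_1(W)$ is not yet known to be torsion. The words even and odd refer to the canonical $\Z/2$-grading.

We use the moduli spaces of Floer cylinders in exact orbifolds from \cite[\S3]{GZ}, but \emph{we omit the constant orbits at singular points from the generators}. These orbits have the largest action, so they never occur in a broken cylinder whose output is one of the other orbits. In particular, the constant curves at singular points, which cause the transversality problems discussed in \cite{GZ}, do not appear in any of our moduli spaces. We obtain a complex $C$, a subcomplex $C_0$ generated by constant orbits, and a quotient $C_+$ generated by non-constant orbits. Here $H^*(C_0)=H^*(W^\circ)$. We write $\delta$ for the connecting map from $H^*(C_+)$ to $H^*(C_0)$, and also for its equivariant versions.

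Let $\Gamma$ be $\Z/p$ or $S^1$. We use the Borel construction \cite{BO,Hu,SZ}. Choose a family of Floer data parametrized by $w\in S^{2N-1}$ and invariant under simultaneous rotation of $w$ and $t$ by $\Gamma$. Choose a Morse function on $S^{2N-1}/\Gamma$ with one critical point $e_j$ of each index $j<2N$, where $j$ is even if $\Gamma=S^1$. The equivariant complex $E_\Gamma$ has generators $xe_j$, and its differential counts flow lines coupled to Floer cylinders. It has a subcomplex $E_{\Gamma,0}$ and a quotient $E_{\Gamma,+}$ as before. The differential does not decrease $j$, and the part preserving $j$ is the differential of $C$, up to sign. Put $|xe_j|=|x|+j$.

On $W$ we take the data independent of $t$ and $w$. Cylinders between constant orbits are then gradient lines, so $E_{\Gamma,0}$ is the product Morse complex and
\[
H^*(E_{\Gamma,0})=H^*(W^\circ)\otimes H^*(S^{2N-1}/\Gamma).
\]
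We write $u$ for the standard generator of $H^2(B\Gamma)$, so that $e_{2j}$ represents $u^j$. When $N=\infty$ we use shift-invariant data, which makes the differential $u$-linear.

\subsection{Operations and neck-stretching}
We need three kinds of operations.

\smallskip\noindent
(a) The differentials of $C$ and $E_\Gamma$.

\smallskip\noindent
(b) The continuation maps that increase the slope, and the pull-back $\rho\colon E_{S^1}\to E_{\Z/p}$ along $S^{2N-1}/(\Z/p)\to\C\mathbb P^{N-1}$. The map $\rho$ counts cylinders coupled to a half flow line in each of the two bases. It is the identity on the coefficient of $e_0$.

\smallskip\noindent
(c) An operation $\Sigma$ on $E_{\Z/p}$, for finite $N$. It depends on a complex line bundle $\cL$ on $\widehat W$, trivialized outside a compact subset of the interior of $W^\circ$. Choose a generic family of sections $\sigma_w$ of $\cL$, $w\in S^{2N-1}$, equal to $1$ outside that subset. Put $\tau=e^{2\pi i/p}$. Then $\Sigma$ counts rigid pairs of a parametrized flow line $w(s)$ and a Floer cylinder $v(s,t)$ satisfying
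\begin{equation}\label{eq:constraint}
\sigma_{\tau^kw(0)}\big(v(0,k/p)\big)=0,\qquad k=0,\dots,p-1 .
\end{equation}
The group $\Z/p$ permutes these $p$ complex equations, so the condition and its coorientation descend to the quotient. The one-dimensional moduli spaces have only the usual breaking at their ends. Hence $\Sigma$ is a chain map.

\smallskip
All these operations preserve the subcomplexes generated by constant orbits.

\begin{lemma}\label{lem:Sigma0}
Let $y=c_1(\cL)$. On $H^*(E_{\Z/p,0})$, the map $\Sigma$ is multiplication by $-u^{p-1}y$.
\end{lemma}

\begin{proof}
If $v$ is independent of $t$, then \eqref{eq:constraint} says that a gradient line in $W^\circ\times S^{2N-1}/(\Z/p)$ meets the zero set of a section of the tensor product of $\cL$ with the bundle of the regular representation. The section is transverse for generic $\sigma$, because the points $\tau^kw$ are distinct. So $\Sigma$ is the cup product with the Euler class
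\[
\prod_{k=0}^{p-1}(y+ku)=y^p-u^{p-1}y .
\]
Finally, $y^p=0$ since $p>n$.
\end{proof}

The next lemma extends the estimate of \cite[Proposition 3.3]{Z2} to these operations. We stretch along a copy of $Y$ just inside $\partial W$, outside the set where $\cL$ is not trivialized.

\begin{lemma}\label{lem:stretch}
Suppose the neck is sufficiently long, and consider the induced operations on the quotients generated by non-constant orbits. Those of type {\rm(a)} raise the degree by at least $1$, those of type {\rm(b)} do not decrease it, and $\Sigma$ raises it by at least $2p\mu$. In {\rm(a)} and {\rm(b)}, the terms attaining the bound preserve the class of the orbit.
\end{lemma}

\begin{proof}
We stretch before adding the Morse function, so that $H$ vanishes on $W$. Suppose that cylinders from $xe_i$ to $x'e_j$ exist for arbitrarily long necks, and take a limit building \cite{BEHWZ}. A piece of its top level whose output is a non-constant Hamiltonian orbit must also have such an orbit as input. Otherwise Stokes' theorem would give it negative energy. The top level is therefore a possibly broken cylinder from $x$ to $x'$ in the symplectization, with additional negative punctures at Reeb orbits $\gamma_1,\dots,\gamma_m$.

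Generic domain-dependent data near the Hamiltonian orbits make the top level regular. If it is unbroken, its moduli space has dimension
\[
|x'e_j|-|xe_i|-\kappa-\sum_{k=1}^m\lSFT(\gamma_k),
\]
where $\kappa=1$ in case (a) and $\kappa=0$ in case (b). In case (c) each of the $p$ marked points is mapped below the neck, so it becomes a puncture of the top level. These $p$ punctures have distinct fixed positions. Thus $m\geq p$ and $\kappa=2p$. Breaking only lowers the dimension.

The dimension is non-negative, so \eqref{eq:lsft} gives
\[
|x'e_j|-|xe_i|\geq\kappa+m(2\mu-2).
\]
This proves the bounds. Equality in (a) or (b) forces $m=0$, and then the top level is a homotopy from $x$ to $x'$ in the symplectization.

Only finitely many moduli spaces have to be excluded. For $N=\infty$ this follows from shift invariance, since the strict inequality is automatic when $j-i$ is large. Their compactifications are therefore all empty for some finite neck length. They remain empty when we add a sufficiently small Morse function and perturb the data slightly.
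\end{proof}

From now on all data are chosen as in Lemma \ref{lem:stretch}. Let $d_1$ be the part of the differential of $C_+$ that raises the degree by exactly one. The following is what we use from \cite{Z2}.

\begin{proposition}[{\cite[\S2.2, Theorem 3.2, Propositions 3.3, 3.4 and their proofs]{Z2}}]\label{prop:zhou}
Fix $A\geq1$, and let the slope be sufficiently large.
\begin{enumerate}
\item In degrees at least $-A$, the cohomology of $(C_+,d_1)$ is odd and has dimension one in each class $(g)$. Suppose the Morse--Bott families are perturbed by Morse functions with a unique minimum. Then the generator is the orbit $x_{(g)}$ of largest action in its class. We have $|x_{(g)}|\geq-1$ and $|x_{(1)}|=-1$.
\item If a cocycle $b\in C_+$ is the sum of $x_{(1)}$ and terms of larger degree, then the component of $\delta b$ in $H^0$ is $\pm|G|$.
\item If $W$ is a manifold, then $H^*(W)$ is even, and $\delta$ takes cocycles with leading terms $x_{(g)}$, $(g)\in\Conj(G)$, to a basis of $H^*(W)$.
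\end{enumerate}
\end{proposition}

Parts (1) and (2) are proved by stretching until all the curves concerned lie in the symplectization. They therefore hold for orbifold fillings too, and are used in that generality in \cite[\S6.3]{Z2}.

\subsection{Proof of Theorem \ref{thm:H2}}
Suppose that $H^2(W^\circ;\Q)\neq0$. The boundary and the links of the singular points are rational homology spheres. Hence there is a bundle $\cL$ as in (c) whose first Chern class has infinite order in $H^2(W^\circ;\Z)$. Choose $p$ so large that its reduction $y\in H^2(W^\circ;\F)$ is nonzero and
\begin{equation}\label{eq:plarge}
p(\mu-1)\geq n .
\end{equation}
Take $N=p$, and apply Proposition \ref{prop:zhou} with $A=2p$.

Part (1) of that proposition has the following consequence. If all terms of an even cocycle of $C_+$ have degree at least $s\geq-A$, then it has an odd primitive whose terms have degree at least $s-1$. Indeed, its part of lowest degree is $d_1$-closed, hence $d_1$-exact. We subtract the corresponding coboundary and repeat.

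Applying this to the differential of $x_{(1)}$, whose terms have positive degree, we correct $x_{(1)}$ by terms of larger degree to a cocycle $b_0\in C_+$. We extend $b_0$ to an odd cocycle
\[
b=\sum_{j=0}^{p-1}b_je_{2j}\in E_{S^1,+}
\]
all of whose terms have degree at least $-1$. Given $b_0,\dots,b_{j-1}$, the obstruction is the coefficient of $e_{2j}$ in the differential of the partial sum. It is an even cocycle of $C_+$, and its terms have degree at least $-2j$ by Lemma \ref{lem:stretch}. So $b_j$ exists, with terms of degree at least $-2j-1$.

By Lemma \ref{lem:stretch}, all terms of $\Sigma\rho(b)\in E_{\Z/p,+}$ have degree at least $2p\mu-1$. Every generator of this complex has degree less than $2n+2p-1$. So \eqref{eq:plarge} gives $\Sigma\rho(b)=0$. As $\Sigma$ commutes with the connecting map, Lemma \ref{lem:Sigma0} yields
\[
u^{p-1}y\cdot\delta\rho(b)=0\quad\text{in } H^*(W^\circ)\otimes H^*\big(S^{2p-1}/(\Z/p)\big).
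\]
The degree zero component of $\delta\rho(b)$ is $\pm|G|$ by Proposition \ref{prop:zhou}(2), so this class is invertible. But $u^{p-1}y\neq0$, a contradiction. \qed

\section{The equivariant product and conjugacy classes}\label{s4}

In this section $W$ is a manifold. We prove the following.

\begin{proposition}\label{prop:rational}
If $Y$ has an exact filling, then $G$ is $\Z/2$ or $Q_8$.
\end{proposition}

\subsection{Splitting by classes}
Fix a prime $p$ as in \S\ref{s3}, and put $\Gamma=\Z/p$. Take $H$ of large slope as in Proposition \ref{prop:zhou}, and let $H^{(p)}_t=pH_{pt}$. After an arbitrarily small perturbation of $H$, the iterate $H^{(p)}$ is non-degenerate and the numbers $\cA(x_{(g)})$ are pairwise distinct. Write $C$ and $C'$ for the Floer complexes of $H$ and $H^{(p)}$.

Let $E$ be the $\Gamma$-equivariant complex of $H^{(p)}$ with $N=\infty$. This Hamiltonian is $\Gamma$-invariant, so only the almost complex structure needs to depend on $w$. Thus $E$ is filtered by action. Superscripts such as $E^{>a}$ denote the subcomplexes of this filtration.

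By Theorem \ref{thm:H2}, $c_1(W)$ is torsion. The degree, extended to constant orbits by the Morse index, is now a $\Q$-grading. Differentials have degree one and continuation maps have degree zero. By Lemma \ref{lem:stretch}, the complexes $C_+$, $C'_+$ and $E_+$ are direct sums indexed by $\Conj(G)$, and the continuation map $C_+\to C'_+$ respects the sums.

In particular, $x_{(g)}$ is a cocycle of $C_+$. Its differential in $C$ is a cocycle $y_{(g)}\in C_0$, and by Proposition \ref{prop:zhou}(3) the classes $y_{(g)}$ form a homogeneous basis of $H^*(W)$. Continuation commutes with $\delta$. Applying Proposition \ref{prop:zhou}(1) to $C'$, we conclude that
\begin{equation}\label{eq:lines}
\delta\colon H^{\geq-1}(C'_+)\to H^*(W)\text{ is an isomorphism taking the summand $(h)$ to }\F y_{(h)} .
\end{equation}

For $S\subset\Conj(G)$, let $E_{+,S}$ be the sum of the summands of $E_+$ indexed by $S$.

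\begin{lemma}\label{lem:leading}
If $u^My_{(g)}\in\delta H^*(E_{+,S})$ for some $M\geq0$, then $(g)\in S$.
\end{lemma}

\begin{proof}
Write $u^My_{(g)}=\delta b$ with $b=\sum b_je_j\in E_{+,S}$ a homogeneous cocycle. For $j\leq2M$ we have $|b_j|\geq|y_{(g)}|-1\geq-1$. Let $j$ be the least index with $b_j\neq0$. Then $b_j$ is a cocycle of $C'_+$, and $\pm\delta b_j$ is the coefficient of $e_j$ in $\delta b$.

If $j<2M$, this coefficient vanishes, so $b_j$ is exact by \eqref{eq:lines}. We can then remove it by adding to $b$ a coboundary in $E_{+,S}$. After finitely many steps $j=2M$, and $y_{(g)}=\pm\delta b_{2M}$. By \eqref{eq:lines}, $y_{(g)}$ lies in the span of the $y_{(h)}$ with $(h)\in S$.
\end{proof}

\subsection{The product}
Shelukhin and Zhao \cite[Theorem 1 and \S8]{SZ}, extending \cite{Se}, construct the equivariant pair-of-pants product. For generic $a$ it gives maps
\[
\cP\colon H^*\big(\Gamma;(C^{>a})^{\otimes p}\big)\longrightarrow H^*(E^{>pa}),
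\]
compatible with decreasing $a$. Their setting includes ours: the Reeb flow is periodic and the slope is slightly above an integer, so near infinity the time-one map of $H$ is a short Reeb flow. For small negative $a$ we obtain a map $H^*(\Gamma;C_0^{\otimes p})\to H^*(E_0)$.

\begin{lemma}\label{lem:steenrod}
If $y\in C_0$ is a cocycle of degree $2i$, then $\cP(y^{\otimes p})=c\,u^{i(p-1)}y$ in $H^*(E_0)$ for some $c\in\F^\times$.
\end{lemma}

\begin{proof}
We identify $\cP$ with the Steenrod power by the gluing argument of Wilkins \cite{Wi}, who treats $p=2$; see \cite{BSWX} for these operations at odd primes. The curves concerned have constant asymptotics and stay in $W$. We may therefore replace $H$ by a Hamiltonian of small slope, for which the PSS maps induce the identifications of $H^*(C_0)$ and $H^*(E_0)$ used above.

Glue a PSS plane to each input of $\cP$. The result is a plane with one output and $p$ marked points spaced evenly on a circle. Shrink the circle to the origin. This is a family of domains with $\Gamma$-action, and no spheres bubble off because $W$ is exact. It gives a chain homotopy
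\[
\cP\circ{\rm PSS}^{\otimes p}\simeq{\rm PSS}_\Gamma\circ\Delta^*,
\]
where $\Delta^*\colon H^*_\Gamma(W^p)\to H^*_\Gamma(W)$ is restriction to the diagonal.

Thus $\cP(y^{\otimes p})$ is the total Steenrod power of $y$. It is a nonzero multiple of $u^{i(p-1)}y$ plus terms involving the reduced powers $P^jy$ with $j\geq1$ and the Bocksteins $\beta P^jy$ with $j\geq0$. The former vanish since $2(p-1)>2n$. The latter vanish since $H^*(W)$ is even.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rational}]
Fix $(g)$, and choose a generic $a$ just below $\cA(x_{(g)})$. The elements $x_{(g)}$ and $y_{(g)}$ span an acyclic subcomplex of $C^{>a}$. Its $p$-th tensor power is acyclic too, so $y_{(g)}^{\otimes p}$ vanishes in $H^*(\Gamma;(C^{>a})^{\otimes p})$. By Lemma \ref{lem:steenrod}, a class $u^My_{(g)}$ vanishes in $H^*(E^{>pa})$. Hence
\[
u^My_{(g)}=\delta b\quad\text{for some }b\in H^*(E_+^{>pa}).
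\]
Put
\[
S=\big\{(f^p): \cA(x_{(f)})\geq\cA(x_{(g)})\big\}.
\]
An orbit of $H^{(p)}$ that is fixed by $\Gamma$ and has action greater than $pa$ is the $p$-th iterate of an orbit of $H$ with action greater than $a$. Since $x_{(f)}$ has the largest action in its class, every non-constant such iterate has its class in $S$.

Consider the summand of $E_+^{>pa}$ indexed by a class outside $S$. The group $\Gamma$ acts freely on its orbits. The graded pieces of its action filtration therefore compute the cohomology of $\Gamma$ with coefficients in finitely generated free $\F[\Gamma]$-modules. So the summand has finite-dimensional cohomology, on which $u$ is nilpotent for degree reasons. After multiplying $b$ by a power of $u$, we may thus assume that it is supported on $S$. Lemma \ref{lem:leading} gives $(g)\in S$.

The map $(f)\mapsto(f^p)$ is a permutation of $\Conj(G)$, and we have shown that $\cA(x_{(f^p)})\leq\cA(x_{(f)})$ for all $f$. Summing over the classes shows that equality always holds. The actions are distinct, so $f^p$ is conjugate to $f$. This holds for every large prime $p$. By Dirichlet's theorem, each $f\in G$ is conjugate to every generator of $\langle f\rangle$. Lemma \ref{lem:rational} completes the proof.
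\end{proof}

\section{Fundamental groups}\label{s5}

The results of this section will be applied to covers of a filling, so we change the standing assumptions. Here $G\subset SU(n)$ is a possibly trivial finite group acting freely on the sphere, with $n\geq3$ and $\age(g)\geq2$ for $g\neq1$. It preserves a subspace $0\neq V\neq\C^n$ satisfying (i) or (ii) of Theorem \ref{thm:unique}. We let $W$ be a compact connected exact orbifold with convex boundary, \emph{one component} of which is $Y=S^{2n-1}/G$. We assume that the canonical bundle of $W^\circ$ is trivial, and trivialize it as in Lemma \ref{lem:CY}.

For a cyclic subgroup $K\subset G$, the transfer $\Ver_K\colon G\to K$ is induced by the map $H_1(Y;\Z)\to H_1(S^{2n-1}/K;\Z)=K$ that sends a loop to its full preimage.

\begin{proposition}\label{prop:pi1}
Under these assumptions, $\partial W=Y$ and $G\to\pi_1(W^\circ)$ is surjective. If $g\in G$ maps to zero in $H_1(W^\circ;\Z)$, then $\Ver_K(g)=1$ for every cyclic subgroup $K\subset G$.
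\end{proposition}

Every cyclic subgroup preserves a line in $V$, and transfers are transitive. We may therefore fix a unit vector $\eta\in V$ and assume that $K$ is the full stabilizer of $\C\eta$. It is cyclic, since it acts on $\C\eta$ by a faithful character $\chi$.

\subsection{Holomorphic planes}
Choose a compatible almost complex structure on $\widehat W$ that is standard on the end over $Y$ and near the singular points, cylindrical on any other ends, and generic elsewhere. A \emph{plane} is a non-constant finite energy holomorphic orbifold map $v\colon\C\to\widehat W$ whose puncture goes to the end over $Y$. We allow finitely many orbifold points in the domain, mapped to singular points with nontrivial local monodromy. By the maximum principle, planes do not enter the other ends.

Near infinity a plane has a multivalued lift to $\C^n$, with some monodromy $g\in G$ and an expansion
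\begin{equation}\label{eq:puiseux}
\tilde v(\zeta)=\sum_{l\leq l_0}a_l\zeta^l,\qquad ga_l=e^{2\pi il}a_l,\quad a_{l_0}\neq0 .
\end{equation}
The number $l_0>0$ is the period of the asymptotic Reeb orbit, and we call it the \emph{period} of $v$. Every plane is the composition of a polynomial with a simple plane.

Define a finite set $\Lambda$ of subspaces of $V$. In case (i), $\Lambda=\{V\}$. In case (ii), $\Lambda$ consists of $\C\eta$ and the eigenlines in $V$ of the elements $g\neq\pm1$. Ages in $SU(n)$ are integers, so in both cases
\begin{equation}\label{eq:ageL}
\age(g)\geq\dim L+1\qquad\text{for all }g\neq1\text{ and }L\in\Lambda .
\end{equation}
Call a plane \emph{short} if its period is less than $1$ and some lift near infinity stays within bounded distance of some $L\in\Lambda$. The simple plane underlying a short plane is short. Let $B\subset\widehat W$ be the union of the singular points and the images of all short planes.

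\begin{lemma}\label{lem:B}
The set $B$ is covered by countably many smooth images of manifolds of real dimension at most $2n-4$.
\end{lemma}

\begin{proof}
Consider the simple short planes with a given subspace $L$, monodromy $g$, and local monodromies $h_1,\dots,h_r$ at their orbifold points. We have $g\neq1$ because $0<l_0<1$. Such a plane cannot lie in the end, so it meets the region where the almost complex structure is generic. These planes therefore form a manifold of the expected dimension.

First fix the positions of the orbifold points and the terms of \eqref{eq:puiseux} with $l>0$. Variations of $v$ are then bounded at infinity. On the $e^{2\pi i\theta}$-eigenspace of $g$, $0<\theta<1$, they vanish to order at least $1-\theta$ in $1/\zeta$. So they are sections of a rank $n$ orbibundle over the sphere whose age at infinity is $\age(g^{-1})$. Its degree is zero by our choice of trivialization. The orbifold Riemann--Roch formula \cite{CR} gives the complex index
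\[
n-\age(g^{-1})-\sum_{k=1}^r\age(h_k).
\]

The positions contribute $r$ complex parameters, and $\age(h_k)\geq1$ by Lemma \ref{lem:CY}. The terms with $0<l<1$ have their coefficients in distinct eigenspaces of $g$ on $L$, so they contribute at most $\dim L$ parameters. By \eqref{eq:ageL}, the space of parametrized planes has real dimension at most $2(n-1)$.

Translating $\zeta$ preserves shortness, so every point on one of these planes is a value $v(0)$. Rescaling $\zeta$ is a free and proper $\C^*$-action preserving $v(0)$. The quotient has real dimension at most $2n-4$.
\end{proof}

Let $\cM$ be the space of parametrized planes without orbifold points that have a lift near infinity of the form
\[
\tilde v(\zeta)=\zeta\eta+O(1).
\]
This lift is unique. Put $\ev(v)=v(0)$. The group $K$ acts on $\cM$ by $(kv)(\zeta)=v(\chi(k)^{-1}\zeta)$, the new lift being $k\tilde v(\chi(k)^{-1}\zeta)$. The map $\ev$ is invariant.

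The linearized problem is a Cauchy--Riemann operator on a bundle of rank $n$ and degree zero over the sphere. Elements of $\cM$ contained in the end lift to affine lines and are regular. All other simple elements are regular by genericity. So the simple elements form a manifold of dimension $2n$, with a canonical orientation that $K$ preserves.

If $v\in\cM$ is multiply covered, then its underlying simple plane is short, and $\ev(v)\in B$. This applies in particular if $v$ is fixed by a nontrivial element of $K$.

Write $z'$ for the component of $z\in\C^n$ in $V^\perp\neq0$. Put $\widetilde\Omega=\{|z'|>1\}\subset\C^n$ and $\Omega=\widetilde\Omega/G\subset\widehat W$. Since $\widetilde\Omega$ is connected, every element of $G$ is represented by a loop in $\Omega$. Let $\phi\colon\widehat W\to\R$ equal $|z'|$ on $\Omega$ and $1$ elsewhere.

\begin{lemma}\label{lem:far}
The function $\phi$ is constant along each $v\in\cM$. Over $\Omega$, the map $\ev$ is the covering $\widetilde\Omega\to\Omega$, and $K$ acts on $\widetilde\Omega$ linearly.
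\end{lemma}

\begin{proof}
The function $\phi\circ v$ is subharmonic and bounded on $\C$, hence constant. If the constant exceeds $1$, then $v$ lies in $\Omega$ and lifts to an entire map $\zeta\eta+O(1)$. This map equals $\zeta\eta+z$ for some $z\in\widetilde\Omega$. Conversely, each such line gives an element of $\cM$. The formula for the action takes $z$ to $kz$.
\end{proof}

\subsection{Compactness}

\begin{lemma}\label{lem:compact}
If $v_\nu\in\cM$ and $v_\nu(0)\to q\in\widehat W\setminus B$, then a subsequence converges in $\cM$.
\end{lemma}

\begin{proof}
Apply Morse--Bott SFT compactness \cite{BEHWZ}, with orbifold Gromov compactness \cite{CR} near the singular points. The limit building has genus zero and one positive end. By exactness every non-constant component has a positive puncture, and hence exactly one. The level in $\widehat W$ thus consists of planes $P_0,\dots,P_s$, where $P_0$ passes through $q$. Let $l_i$ and $g_i$ be their periods and monodromies. The upper levels show that $\sum l_i\leq1$, and that $g_0^{-1}$ is a product of conjugates of $g_1,\dots,g_s$.

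Suppose $s=0$. Then $g_0=1$, so $l_0=1$ and there are no upper levels. Hence $v_\nu(c_\nu\zeta)$ converges to $P_0$ for some $c_\nu\in\C^*$. By Cauchy's formula, after passing to a subsequence, $c_\nu\eta$ converges to the leading coefficient of a lift of $P_0$. So $c_\nu$ converges in $\C^*$, and $v_\nu$ converges in $\cM$.

Now suppose $s\geq1$, so that $l_0<1$. We show that $P_0$ is short, contradicting $q\notin B$. By Lemma \ref{lem:far}, $\phi$ is bounded on each $P_i$. Thus each $P_i$ stays within bounded distance of $V$ near infinity. This settles case (i).

In case (ii), write the eigenvalues of $g$ on $V$ as $e^{\pm2\pi i\|g\|}$ with $0\leq\|g\|\leq\frac12$. Up to scale, $\|g\|$ is the distance from the identity in the round sphere $SU(2)$. It is therefore conjugation invariant and subadditive. The leading coefficient of $P_i$ lies in $V$, so $\|g_i\|=\min(l_i,1-l_i)$.

If $\sum l_i<1$, then
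\[
\min(l_0,1-l_0)\leq\sum_{i\geq1}l_i<1-l_0,
\]
and so $l_0<\frac12$. The positive exponents in the expansion of $P_0$ are at most $l_0$ and congruent to $\pm l_0$ modulo $1$. The only one is $l_0$ itself. Hence $P_0$ stays within bounded distance of an eigenline of $g_0\neq\pm1$, and is short.

If $\sum l_i=1$, the upper levels have zero contact area. They are branched covers of the orbit cylinder $(\C\eta\setminus0)/K$. Choose a $K$-invariant conical neighbourhood $U$ of $\C\eta\setminus0$ with $gU\cap U=\emptyset$ for $g\notin K$. By convergence to the building, there is a large $R$ such that, for all large $\nu$, the part of $v_\nu$ in $\{|z|\geq R\}/G$ lies in $U/K$, and $v_\nu(0)$ is not in that part. Let $\psi$ equal $\max(\dist(z,\C\eta),R)$ on $(U\cap\{|z|\geq R\})/K$, and equal $R$ outside $\{|z|\geq R\}/G$. Then $\psi\circ v_\nu$ is subharmonic and bounded, so it is identically $R$. In the limit, $P_0$ stays within distance $R$ of $\C\eta$ near infinity, and is again short.
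\end{proof}

\subsection{Proof of Proposition \ref{prop:pi1}}
Let $Z$ be an interval or a compact oriented surface. By Lemma \ref{lem:B}, a generic map $f\colon Z\to\widehat W$ avoids $B$ and is transverse to $\ev$. By Lemma \ref{lem:compact},
\[
\cM_f=\{(x,v)\in Z\times\cM: f(x)=v(0)\}
\]
is a compact oriented manifold of dimension $\dim Z$, whose boundary lies over $\partial Z$. The group $K$ acts on it freely and preserves the orientation.

Let $f$ be a path starting in $\Omega$. By Lemma \ref{lem:far}, the fibre of $\cM_f$ over the initial point consists of $|G|$ points of the same sign. So some arc of $\cM_f$ joins the two end fibres. In particular the last fibre is nonempty, and $f$ cannot finish in another end of $\widehat W$. This proves $\partial W=Y$.

If $f$ is a loop based in $\Omega$, let $v_t$ be such an arc. The loop $t\mapsto v_t(0)$ is homotopic to $f$. For large $R$, the homotopy $v_t(r)$, $0\leq r\leq R$, moves it into the end while its endpoints stay in $\Omega$. This proves that $G\to\pi_1^{\rm orb}(W)=\pi_1(W^\circ)$ is surjective.

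Finally, suppose that $g$ maps to zero in $H_1(W^\circ;\Z)$. Choose a surface $f\colon Z\to\widehat W$ whose boundary is a loop in $\Omega$ representing $g$. Then $\cM_f\to\cM_f/K$ is a principal $K$-bundle over a compact oriented surface. As $K$ is abelian, the product of its monodromies along the boundary circles is trivial. By Lemma \ref{lem:far}, the boundary of $\cM_f/K$ is the full preimage of the loop in $\widetilde\Omega/K$, and the bundle over it is pulled back from $\widetilde\Omega\to\widetilde\Omega/K$. The product of the monodromies is therefore $\Ver_K(g)$. \qed

\section{Uniqueness and non-existence of fillings}\label{s6}

\subsection{Exact orbifold fillings}
We use three known results.
\begin{enumerate}
\item[(R1)] For $n\geq2$, an exact orbifold filling of $(S^{2n-1},\xi_{\std})$ is a manifold diffeomorphic to $\D^{2n}$ (\cite[Theorem C]{GZ} and \cite{McD}).
\item[(R2)] If a finite group acts smoothly on a homotopy sphere with two fixed points, and freely elsewhere, then the real tangent representations at the fixed points are isomorphic (Atiyah--Bott \cite{AB} and Milnor \cite{Mi}).
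\item[(R3)] A smooth $h$-cobordism between two copies of a linear spherical space form of dimension at least five is a product (\cite[Corollary 12.13]{Mi} for lens spaces, and Kwasik--Schultz \cite{KS} in general).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $W$ be an exact orbifold filling. By Theorem \ref{thm:H2}, the canonical bundle of $W^\circ$ is torsion, so it becomes trivial on a finite connected cover. By Lemma \ref{lem:CY}, a boundary component of this cover is $S^{2n-1}/G'$ with $G'\subset G_1$. Conditions (i) and (ii) pass to subgroups. Proposition \ref{prop:pi1} therefore applies to the cover and shows that its fundamental group is finite.

So the universal orbifold cover $\widetilde W$ of $W$ is compact, and Proposition \ref{prop:pi1} applies to it as well. Its boundary is connected, say $S^{2n-1}/G_0$, and all transfers from $G_0$ to cyclic subgroups are trivial. By Lemma \ref{lem:transfer}, $G_0$ is perfect. It is also solvable, so $G_0=1$. By (R1), $\widetilde W$ is a smooth ball. The deck group is $G$, and it acts linearly on the boundary.

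The space $\widetilde W/G$ is rationally acyclic. Comparing its Euler characteristic with that of $\widetilde W$ gives
\[
\sum_q\Big(1-\frac1{|G_q|}\Big)=1-\frac1{|G|},
\]
where the sum runs over the singular points. Each term is at least $\frac12$, and the right side lies strictly between $0$ and $1$. So there is exactly one singular point $q$, and $G_q=G$.

Glue the linear ball to $\widetilde W$ and apply (R2). It follows that $q$ has a neighbourhood diffeomorphic to $\D^{2n}/G$. The complement of this neighbourhood is universally covered by a ball with a smaller ball removed, so it is an $h$-cobordism between two copies of $Y$. By (R3) it is a collar. Hence $W$ is diffeomorphic to $\D^{2n}/G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By (R1) we may assume $G\neq1$. If $G_1$ is cyclic, then $G$ is solvable, and (i) holds for any $G_1$-invariant line. When $n$ is an odd prime, every finite subgroup of $SU(n)$ acting freely on the sphere is cyclic \cite{KN}. This proves (1). The groups in (2) are solvable, and (ii) holds for one factor $\C^2$. In (3), take an irreducible $G_1$-invariant subspace $V$. Then $\dim V\leq|G|<n/|G|\leq\age(g)$ for all $g\neq1$, so (i) holds.
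\end{proof}

\begin{remark}\label{rmk:left}
Solvability is used only to pass from ``$G_0$ is perfect'' to ``$G_0=1$''. Transfers cannot detect a perfect group such as the binary icosahedral group. Conditions (i) and (ii) are used only in \S\ref{s5}, where they bound the number of unbounded terms in the expansion of a limit plane. Without them our dimension count does not keep such planes away from a generic surface.
\end{remark}

\subsection{Exact fillings}

\begin{proof}[Proof of Theorem \ref{thm:no}]
Suppose that $Y$ has an exact filling $W$. By Proposition \ref{prop:rational}, $G$ is $\Z/2$ or $Q_8$. The only irreducible complex representation of $Q_8$ that is free away from the origin is the standard one in $SU(2)$. So in both cases Corollary \ref{cor} shows that $W$ is diffeomorphic to $\D^{2n}/G$ as an orbifold. This is impossible, because $W$ has no singular point.
\end{proof}

\begin{remark}
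This proof does not use the non-existence theorems of \cite{Z1,Z2}, so it gives an independent proof of Eliashberg's conjecture. This matters for $\RP^7$. The argument in \cite[\S6.2.3]{Z2} asserts that two copies of a spin filling, glued by a reflection of $\RP^7$, form a spin manifold. We were unable to confirm this step: the two spin structures of $\RP^7$ have opposite nonzero Dirac eta invariants, so a reflection exchanges them.
\end{remark}

\appendix
\section{Groups acting freely on spheres}\label{app}

Let $G\subset U(n)$ be a finite group acting freely on the sphere. Its Sylow subgroups are cyclic or generalized quaternion, and every subgroup whose order is a product of two primes is cyclic \cite[\S5.3]{Wo}. The only possible involution is the central element $-1$.

\begin{lemma}\label{lem:transfer}
If $\Ver_K$ is trivial for every cyclic subgroup $K\subset G$, then $G$ is perfect.
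\end{lemma}

\begin{proof}
Suppose that a prime $r$ divides $|G^{\rm ab}|$, and let $P$ be a Sylow $r$-subgroup. The transfer $G^{\rm ab}\to P^{\rm ab}$ is nontrivial, because its composition with $P^{\rm ab}\to G^{\rm ab}$ is multiplication by $[G:P]$. By transitivity, it suffices to show that every nontrivial element of $P^{\rm ab}$ has nontrivial transfer to some cyclic subgroup of $P$.

This is clear if $P$ is cyclic. Otherwise
\[
P=\langle a,b\mid a^{2m}=1,\ b^2=a^m,\ bab^{-1}=a^{-1}\rangle
\]
with $m\geq2$ a power of two, and the nontrivial elements of $P^{\rm ab}$ are $a$, $b$ and $ab$. The transfer to $\langle a\rangle$ sends $b$ and $ab$ to their squares, which equal $-1$. The element $a$ permutes the $m$ cosets of $\langle b\rangle$ in a single cycle, so its transfer to $\langle b\rangle$ is $a^m=-1$.
\end{proof}

\begin{lemma}\label{lem:rational}
If $G\neq1$ and every $x\in G$ is conjugate to all generators of $\langle x\rangle$, then $G$ is $\Z/2$ or $Q_8$.
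\end{lemma}

\begin{proof}
The normalizer of $\langle x\rangle$ maps onto $\Aut\langle x\rangle$. If the order of $x$ is a power of a prime $r$, then a Sylow $r$-subgroup of the normalizer contains $x$ and maps onto the Sylow $r$-subgroup of $\Aut\langle x\rangle$. This excludes elements of order $r^2$ with $r$ odd, since the Sylow $r$-subgroups are cyclic. It also excludes elements of order $8$, since in a cyclic or generalized quaternion group their centralizer has index at most $2$. So the nontrivial odd Sylow subgroups have prime order, the Sylow $2$-subgroups have order at most $8$, and every $2$-element has central square.

Let $x$ have odd prime order $r$. An element of odd prime order that normalizes $\langle x\rangle$ centralizes it, and a $2$-element acts on it with order at most two. The cyclic group $\Aut\langle x\rangle$ therefore has order two, and $r=3$. So $|G|$ divides $24$.

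Suppose $x$ has order $3$. It is inverted by an element $t$ of order $4$. The subgroup $\langle x,t\rangle$ has order $12$ and index at most two, so $\langle x\rangle$ is normal in $G$. If $|G|=12$, then $G/\langle x\rangle\cong\Z/4$, and $t$ is not conjugate to $t^{-1}$. If $|G|=24$, the centralizer of $x$ is cyclic of order $12$ and index two, so its four generators are not all conjugate. Both cases are impossible.

Hence $G$ is $\Z/2$, $\Z/4$ or $Q_8$, and $\Z/4$ does not satisfy the hypothesis.
\end{proof}

\end{document}
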